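\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hnd}{\mathbb{H}^{(k)}(n,d)}
\newcommand{\Gn}[1]{\mathbb{G}^{(k)}(n,#1)}
\newcommand{\cf}{\mathbf{P}}
\newcommand{\fc}{\mathcal{F}}
\newcommand{\ec}{\mathcal{E}}
\newcommand{\sub}{\operatorname{sub}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fee}{\varphi}
\newcommand{\e}{\mathrm{e}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Universality of Random Regular Hypergraphs\thanks{MSC codes: 05C65, 05C80, 05C45, 05C05.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\ge2$, we determine which $k$-graphs appear with probability tending to one in a random regular $k$-graph of large constant degree. They are the $k$-graphs of growing girth that are excluded neither by their maximum degree nor by the first moment method. They may be spanning, and they all appear simultaneously. In particular, for $\Delta\ge2$ and every $d\ge\Delta^{C(k)}$, the random $d$-regular $k$-graph contains a loose Hamilton cycle (if $k-1$ divides $n$) and all spanning loose trees of maximum degree at most $\Delta$. This completes the proof of a conjecture of Dudek, Frieze, Ruci\'nski and \v{S}ileikis. The proof expands the number of copies of a $k$-graph over its subgraphs and bounds each term by letting the number of vertices take complex values.
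\end{abstract}

\section{Introduction}

Fix $k\ge2$. By a \emph{$k$-graph} we mean a finite family of $k$-element sets, called edges. Its vertices are the elements of these sets, so isolated vertices play no role. We write $v(F)$ and $e(F)=|F|$ for the numbers of vertices and edges of $F$. Let $\Hnd$ be drawn uniformly from the $d$-regular $k$-graphs on $[n]$, where $k\mid nd$, and put
\[
N:=nd,\qquad M:=nd/k.
\]
Let $\Gn m$ be a uniformly random family of $m$ subsets of $[n]$ of size $k$. All parameters other than $k$ may depend on $n$, and implied constants depend only on $k$ unless we say otherwise. An event holds \emph{a.a.s.} if its probability tends to one as $n\to\infty$.

The $k$-graph $\Gn m$ needs average degree about $\log n$ just to cover all the vertices. A regular $k$-graph has no such difficulty, and Dudek, Frieze, Ruci\'nski and \v{S}ileikis \cite[Conjecture~1]{DFRS} conjectured that $\Hnd$ a.a.s.\ has a loose Hamilton cycle for all $d\ge d_0(k)$. We identify all the $k$-graphs for which a constant degree is enough.

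The \emph{incidence graph} of a $k$-graph is the bipartite graph that joins each edge to its $k$ vertices. A \emph{cycle of length $g$} in a $k$-graph is a cycle of length $2g$ in its incidence graph. Girth, components, forests and trees are defined accordingly; for $k\ge3$ such trees are often called loose. For $K\ge2$, we say that a $k$-graph $T$ with at most $n$ vertices is \emph{$K$-sparse} if
\begin{itemize}
\item[(S1)] its maximum degree is at most $K$;
\item[(S2)] for every $g$, it has at most $K^g$ cycles of length $g$;
\item[(S3)] $n^{v(F)}\left(K/n^{k-1}\right)^{e(F)}\ge1$ for every connected $F\subset T$.
\end{itemize}
Conditions (S2) and (S3) are what the first moment method demands of a given subgraph of a random $k$-graph with average degree of order $K$. Our main result says that, at the cost of a power of $K$, there is no other obstruction.

\begin{theorem}\label{thm:main}
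For every $k\ge2$ there is a constant $C$ with the following property. If $K\ge2$, $K^C\le d\le\binom{n-1}{k-1}$ and $d+g\to\infty$, then a.a.s.
\[
\Hnd\text{ contains a copy of every $K$-sparse $k$-graph of girth at least }g.
\]
\end{theorem}

The girth is thus restricted only when $d$ is bounded, and in that case the restriction is needed.

\begin{corollary}\label{cor:char}
Let $T_n$ be a $k$-graph with at most $n$ vertices, $n=1,2,\dots$. The following are equivalent.
\begin{itemize}
\item[(i)] For some constant $d$ divisible by $k$, a.a.s.\ $\Hnd$ contains a copy of $T_n$.
\item[(ii)] The girth of $T_n$ tends to infinity, and there is a constant $K$ such that $T_n$ is $K$-sparse for all large $n$.
\end{itemize}
\end{corollary}

For binomial random hypergraphs, the threshold can exceed the first moment bound by a logarithmic factor \cite{KK,FKNP}. Corollary~\ref{cor:char} shows that, at bounded average degree, regularity removes this factor.

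The proof and the paper are organized as follows. In Section~\ref{sec:prelim} we pass to the configuration model and consider the number of copies of $T$ divided by its mean. We write this ratio as $\sum_{F\subset T}Y_F$, where $Y_F$ depends only on the isomorphism type of $F$. There are only exponentially many sparse types with a given number of edges, so an exponentially small bound on $Y_F$ handles all $T$ at once. In Section~\ref{sec:embedding} we obtain such a bound. The quantity $\E Y_F^2$ is a rational function of $n$. It is easy to estimate when $|n|$ is comparable to $v(F)$, and regularity forces it to decay quickly at infinity. The maximum principle then covers the values in between. This gives universality with probability close to one. In Section~\ref{sec:cycles} a zero--one law raises the probability to $1-o(1)$ for constant $d$, and in Section~\ref{sec:loops} we treat growing $d$. Two technical propositions are proved in Section~\ref{sec:rest}.

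Several ingredients are borrowed. Expansions of subgraph counts over smaller subgraphs were developed by Janson \cite{J94}. Combining a crude bound on a rational function of $n$ with its behavior at infinity is in the spirit of the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTH}. The role of short cycles was discovered by Robinson and Wormald \cite{RW} (see also \cite{J95}). We also use the classical Mayer expansion, and switchings as in \cite{MW,DFRS}.

Spanning structures in random regular hypergraphs of constant degree have so far been found one at a time. Robinson and Wormald \cite{RW} found Hamilton cycles for $k=2$. For $k\ge3$, the exact degree needed was determined by Cooper, Frieze, Molloy and Reed \cite{CFMR} for perfect matchings, by Altman, Greenhill, Isaev and Ramadurai \cite{AGIR} for loose Hamilton cycles, and by Greenhill, Isaev and Liang \cite{GIL} for the existence of some spanning tree. Here a \emph{loose Hamilton cycle} consists of $n/(k-1)$ cyclically arranged edges covering $[n]$, in which consecutive edges share one vertex and all other pairs are disjoint. Such cycles were found for $\log n\ll d\ll n^{k-1}$ in \cite{DFRS,DFRS2}. As noted in \cite{AGIR}, these results do not settle the conjecture for unbounded $d=O(\log n)$.

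More is known about prescribed trees when $k=2$. Alon, Krivelevich and Sudakov \cite{AKS} embedded all nearly spanning trees of bounded degree into expanders of constant degree, and asked about spanning ones. Pavez-Sign\'e \cite{PS} treated spanning trees with linearly many leaves. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e \cite{HMMP} treated all spanning trees of bounded degree, under a spectral condition that needs polylogarithmic $d$. Diskin, Hoshen and Zhukovskii \cite{DHZ} tiled random $d$-regular graphs with any tree on at most $(1-\eps)d/\log d$ vertices.

A forest of maximum degree at most $K$ is $K$-sparse, and a loose Hamilton cycle is $2$-sparse. Hence Theorem~\ref{thm:main} gives the following.

\begin{corollary}\label{cor:trees}
If $\Delta\ge2$ and $\Delta^C\le d\le\binom{n-1}{k-1}$, then a.a.s.\ $\Hnd$ contains every forest with at most $n$ vertices and maximum degree at most $\Delta$. If $(k-1)\mid n$, it a.a.s.\ contains a loose Hamilton cycle as well.
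\end{corollary}

Theorem~\ref{thm:main} also covers $k$-graphs with many cycles. Examples with bounded $K$ are all factors consisting of loose cycles of length at least $\log_2n$, all subdivisions of bounded degree graphs by loose paths of length at least $\log_2 n$, and (for $k=2$) all planar graphs of bounded degree and girth at least $\log_2n$.

The proof yields two further results. The first counts the copies.

\begin{theorem}\label{thm:count}
Let $K\ge2$, $d\ge K^C$ and $\eps>0$ be constants, and let $g\to\infty$. There is a constant $b>0$ such that for large $n$ the following holds with probability at least $1-\eps$. For every $K$-sparse $T$ of girth at least $g$, the number of copies of $T$ in $\Hnd$ is between $b$ and $1/b$ times its expectation.
\end{theorem}

\begin{theorem}\label{thm:Gnm}
For every $k\ge2$ there is a constant $C'$ such that if $K\ge2$ and $K^{C'}n\log n\le m\le\binom nk$, then a.a.s.\ $\Gn m$ contains every $K$-sparse $k$-graph.
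\end{theorem}

For $k=2$ and trees of bounded degree, Theorem~\ref{thm:Gnm} is the theorem of Montgomery \cite{M}, which confirmed a conjecture of Kahn. See \cite{CLZ} for recent work on that case. We do not use these results.

\section{Preliminaries}\label{sec:prelim}

We write $(x)_r=x(x-1)\cdots(x-r+1)$. For a $k$-graph $F$ and a tree $\tau$, let $c_\tau(F)$ be the number of components of $F$ isomorphic to $\tau$. Let $c(F)$ be the total number of components that are trees, and put
\[
x(F):=(k-1)e(F)-v(F)+c(F).
\]
A tree component contributes $0$ to $x(F)$, and a component whose incidence graph has cycle rank $r\ge1$ contributes $r-1$. In particular $0\le x(A)\le x(F)$ for $A\subset F$. Subgraphs of $K$-sparse $k$-graphs are $K$-sparse, and by (S3) every $K$-sparse $F$ satisfies
\begin{equation}\label{eq:excess}
n^{x(F)}\le K^{e(F)}.
\end{equation}
Let $\fc_m$ be the set of isomorphism types of $K$-sparse $k$-graphs with $m$ edges, and let $\sub(F,T)$ be the number of copies of $F$ in $T$.

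\begin{proposition}\label{prop:count}
There is $C_1=C_1(k)$ such that the following holds for every $K$-sparse $T$, with $w(F):=K^{C_1e(F)}/\prod_\tau c_\tau(F)!$.
\begin{itemize}
\item[(i)] A connected $F$ has at most $K^{C_1e(F)}v(T)^{c(F)}$ embeddings into $T$.
\item[(ii)] $\sub(F,T)\le w(F)n^{c(F)}$ for every $F$.
\item[(iii)] $\sum_{F\in\fc_m}w(F)m^{c(F)}\le K^{O(m)}$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Root $F$ at a vertex, chosen on a cycle if there is one. The root has at most $v(T)$ possible images. If it lies on a cycle of length $g\le e(F)$, it has at most $gK^g$ possible images by (S2). The edges can then be embedded one by one, each in at most $k!K$ ways.

(ii) Apply (i) to every component, and forget the order of isomorphic tree components.

(iii) We have $m^c\le\e^mc!$, and $c(F)!/\prod_\tau c_\tau(F)!$ is the number of ways to list the types of the tree components. So it is enough to count sequences of connected $K$-sparse types with $m$ edges in total. Since $m$ has fewer than $2^m$ compositions, it is enough to count connected types with $m$ edges. The incidence graph of such an $F$ has $z\le\min\{(k+1)m,(K+1)n\}$ nodes. It consists of a spanning tree, for which there are $\e^{O(m)}$ choices, and $r\le km$ further edges, for which there are at most $z^{2r}$ choices. If $r\le1$, then $z^{2r}=\e^{O(m)}$. Otherwise $r\le2x(F)$, and $z^{2r}\le K^{O(m)}$ by \eqref{eq:excess}.
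\end{proof}

We use the configuration model \cite{B}. The elements of $[n]\times[d]$ are \emph{points}, the sets $\{v\}\times[d]$ are \emph{cells}, and a set of $k$ points is a \emph{block}. A \emph{configuration} is a family of disjoint blocks. A block that meets $k$ cells projects to a $k$-subset of $[n]$, which we call a \emph{proper edge} of the configuration.

Let $\cf_0$ be a uniformly random configuration with $M$ blocks. For an integer $0\le D\le\sqrt n$, let $\cf=\cf(n,d,D)$ be obtained from $\cf_0$ by deleting $D$ uniformly chosen blocks. The deleted blocks will pay for the switchings in Section~\ref{sec:loops}. A given configuration with $a$ blocks is contained in $\cf$ with probability
\begin{equation}\label{eq:pa}
p_a=\frac{k!^a\,(M-D)_a}{(N)_{ka}}.
\end{equation}
Since $(N)_{ka}\ge(N/\e)^{ka}$ for $a\le M$, every family $S$ of $k$-subsets of $[n]$ satisfies
\begin{equation}\label{eq:spread}
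\Prob(S\text{ consists of proper edges of }\cf_0)\le\left(k!\,\e^kd\,n^{1-k}\right)^{|S|}.
\end{equation}

We call $\cf_0$ \emph{simple} if it has $M$ distinct proper edges. Conditioned on this event, they form $\Hnd$. The incidence graph of $\cf_0$ is the bipartite multigraph in which each point joins its cell to its block. Let $Z_g$ be its number of cycles of length $2g$. For constant $d\ge2$, the variables $Z_1,Z_2,\dots$ converge jointly in distribution to independent Poisson variables $\bar Z_1,\bar Z_2,\dots$ with means
\begin{equation}\label{eq:poisson}
\lambda_g=\frac{(k-1)^g(d-1)^g}{2g}
\end{equation}
(see \cite{B} for $k=2$ and \cite{CFMR} for $k\ge3$). As $Z_1=Z_2=0$ implies simplicity, for constant $d$ the probability that $\cf_0$ is simple is bounded away from zero.

A \emph{flag} of $F$ is a pair $(v,f)$ with $v\in f\in F$. A \emph{placement} $\fee$ of $F$ maps the vertices injectively to cells and, for each $v$, maps the flags at $v$ injectively to points of the cell $\fee(v)$. Each edge $f$ is thereby mapped to a block $\fee(f)$, and $\fee(F)$ is a configuration. With $\fee$ a uniformly random placement, define
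\[
X_F:=\frac{\Prob_\fee(\fee(F)\subset\cf)}{p_{e(F)}},\qquad
Y_F:=\sum_{A\subset F}(-1)^{|F\setminus A|}X_A,
\]
so that $X_\emptyset=Y_\emptyset=1$. These are functions of $\cf$ which depend only on the isomorphism type of $F$. The variable $X_F$ is the number of placements of $F$ inside $\cf$ divided by its mean. If $X_T>0$, then the proper edges of $\cf$ contain a copy of $T$. By M\"obius inversion,
\begin{equation}\label{eq:expansion}
X_T=\sum_{F\subset T}Y_F.
\end{equation}

Two further known results will be needed, only in Section~\ref{sec:loops}.

\begin{theorem}[{\cite[Theorem 1.6]{FKNP}}]\label{thm:FKNP}
There is an absolute constant $A$ with the following property. Let $H$ be a uniformly random member of a family, with repetitions allowed, of subsets of size at most $\ell$ of a finite set $\mathcal X$. Suppose that $\Prob(S\subset H)\le q^{|S|}$ for all $S\subset\mathcal X$. Then a uniformly random subset of $\mathcal X$ of any given size at least $Aq|\mathcal X|\log\ell$ contains a member of the family with probability tending to one as $\ell\to\infty$.
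\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{DFRS2}, \cite[Theorem 1.1]{BIM}}]\label{thm:sandwich}
Let $d\gg\log n$ and $m=o(nd)$. If $d=o(n^{k-1})$ or $k=2$, then there is a coupling in which a.a.s.\ $\Gn m\subset\Hnd$.
\end{theorem}

\section{Embedding sparse $k$-graphs into $\cf$}\label{sec:embedding}

We need two facts about $Y_F$, both proved in Section~\ref{sec:rest}. The first is a crude estimate which remains true for complex values of the parameters.

\begin{proposition}\label{prop:crude}
Let $d\ge8kK$, and let $F$ be $K$-sparse with $m\ge1$ edges and $v$ vertices. There is a rational function $\Phi(\nu,\delta)$ with the following properties.
\begin{itemize}
\item[(a)] If $\nu\ge v$ and $0\le\delta\le\sqrt\nu$ are integers and $k\mid\nu d$, then $\Phi(\nu,\delta)$ is the value of $\E Y_F^2$ for $\cf(\nu,d,\delta)$.
\item[(b)] $\Phi$ is analytic at all complex $(\nu,\delta)$ with $|\nu|\ge4v$ and $|\delta|^2\le|\nu|$.
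\item[(c)] If $(\nu,\delta)$ is as in (a) or (b), and $|\nu|\le n$, then $|\Phi(\nu,\delta)|\le K^{O(m)}d^{-m}$.
\end{itemize}
\end{proposition}

The second fact concerns a fixed $F$, and claims no uniformity in $F$ or $d$. For vertex-disjoint trees $\tau_1,\dots,\tau_r$ and $S\subset[r]$, put $\tau_S=\bigcup_{i\in S}\tau_i$. We write $o_p(1)$ for a term that tends to zero in probability.

\begin{proposition}\label{prop:local}
Fix $d\ge2$, consider only $k$-graphs of maximum degree at most $d$, and let $n\to\infty$.
\begin{itemize}
\item[(a)] For fixed $F$, uniformly in $0\le D\le\sqrt n$,
\[
\E Y_F^2=O_{F,d}\left(n^{2x(F)-2c(F)}\right).
\]
\item[(b)] Let $D=0$. One can assign to each isomorphism type $F$ of nonempty forests an affine function $\ell_F$ of finitely many variables so that, for every forest $F$ with components $\tau_1,\dots,\tau_c$,
\[
n^cY_F=\sum_{\pi}\prod_{S\in\pi}\ell_{\tau_S}(Z_1,Z_2,\dots)+o_p(1),
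\]
where $\pi$ runs over the partitions of $[c]$.
\end{itemize}
\end{proposition}

Together they give a uniform bound.

\begin{lemma}\label{lem:key}
If $d\ge8kK$, $0\le D\le\sqrt n$, $m\ge1$ and $F\in\fc_m$, then
\[
\E Y_F^2\le K^{O(m)}d^{-m}(m/n)^{2c(F)}.
\]
\end{lemma}

\begin{proof}
Write $v=v(F)\le km$, $c=c(F)\le m$ and $x=x(F)$. If $n\le4v$, then $m/n\ge1/(4k)$, and the claim follows from Proposition~\ref{prop:crude}(a) and (c).

Suppose that $n>4v$. Keeping $n,d,D$ and $F$ fixed, consider the rational function
\[
\Psi(z):=z^{4(c-x)}\,\Phi(nz^2,Dz).
\]
By Proposition~\ref{prop:crude}(b), it has no poles in the region $|z|\ge z_0$, where $z_0:=\sqrt{4v/n}<1$. For a positive integer $z$, the number $\Phi(nz^2,Dz)$ is the value of $\E Y_F^2$ for $\cf(nz^2,d,Dz)$. So Proposition~\ref{prop:local}(a) shows that $\Psi$ is bounded on the positive integers. Being rational, $\Psi$ is therefore analytic at infinity. The maximum principle and Proposition~\ref{prop:crude}(c) give
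\[
\E Y_F^2=\Psi(1)\le\max_{|z|=z_0}|\Psi(z)|\le(4v/n)^{2c-2x}K^{O(m)}d^{-m}.
\]
Finally, $(4v/n)^{-2x}\le n^{2x}\le K^{2m}$ by \eqref{eq:excess}.
\end{proof}

By Lemma~\ref{lem:key} and Proposition~\ref{prop:count}(iii), there is $C_2=C_2(k)$ such that for all $m\ge1$
\begin{equation}\label{eq:level}
\sum_{F\in\fc_m}w(F)\,n^{c(F)}\,\E|Y_F|\le\eta^m,\qquad\eta:=K^{C_2}/\sqrt d.
\end{equation}
Choose $C_0=C_0(k)$ so large that $d\ge K^{C_0}$ implies $d\ge8kK$ and $\eta\le d^{-1/4}\le1/5$.

\begin{lemma}\label{lem:embed}
If $d\ge K^{C_0}$ and $0\le D\le\sqrt n$, then
\[
\E\max_T|X_T-1|\le\frac{\eta}{1-\eta}\le\frac14,
\]
where the maximum is over all $K$-sparse $T$. In particular, with probability at least $1-\eta/(1-\eta)$ the proper edges of $\cf$ contain every $K$-sparse $k$-graph.
\end{lemma}

\begin{proof}
By \eqref{eq:expansion} and Proposition~\ref{prop:count}(ii),
\[
|X_T-1|\le\sum_{m\ge1}\sum_{F\in\fc_m}w(F)\,n^{c(F)}|Y_F|.
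\]
The right-hand side does not depend on $T$. Apply \eqref{eq:level} and Markov's inequality.
\end{proof}

\section{Taking account of short cycles}\label{sec:cycles}

In this section $K$ and $d\ge K^{C_0}$ are constants and $D=0$. Now $X_T$ need not be concentrated, because it is affected by the short cycles of $\cf_0$. We show that their effect is multiplicative, so that they cannot bring $X_T$ down to zero.

\begin{lemma}\label{lem:const}
Let $g\to\infty$. For every $\eps>0$ there is $b>0$ such that for large $n$, with probability at least $1-4\eps$, every $K$-sparse $T$ of girth at least $g$ satisfies $X_T\ge b$.
\end{lemma}

\begin{proof}
Below, $\tau$ and $F$ range over isomorphism types of trees and forests of maximum degree at most $K$. Introduce a variable $s_\tau$ for each $\tau$, and put $s^F:=\prod_\tau s_\tau^{c_\tau(F)}/c_\tau(F)!$. For a formal power series, set
\[
\Big\|\sum_Fa_Fs^F\Big\|:=\sum_F|a_F|\,w(F).
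\]
This is the value of $\sum_F|a_F|s^F$ at $s_\tau=K^{C_1e(\tau)}$. Hence the series of finite norm form a Banach algebra, and each of them is bounded by its norm on the box $\mathcal B:=\prod_\tau[0,K^{C_1e(\tau)}]$.

Define the random formal series
\[
\mathcal L:=\sum_{F\ne\emptyset}\ell_F(\bar Z_1,\bar Z_2,\dots)\,s^F,\qquad W:=\exp\mathcal L=\sum_Fy_Fs^F.
\]
By Proposition~\ref{prop:local}(b) and the exponential formula, the variables $n^{c(F)}Y_F$ converge jointly in distribution to the $y_F$. By \eqref{eq:level} and Fatou's lemma,
\begin{equation}\label{eq:limlevel}
\sum_{e(F)=m}w(F)\,\E|y_F|\le\eta^m,\qquad m\ge1.
\end{equation}
Thus $\E\|W-1\|\le1/4$, and $\|W-1\|\le1/2$ with probability at least $1/2$. On this event the series for $\log W$ converges in norm. Therefore
\begin{equation}\label{eq:half}
\Prob(\|\mathcal L\|<\infty)\ge1/2.
\end{equation}

We claim that this probability equals one. Since the $\ell_F$ are affine, we can write $\mathcal L=\mathcal L_0+\sum_{j\ge1}\bar Z_j\mathcal L_j$ with deterministic series $\mathcal L_j$, the sum being finite in each coefficient. Suppose that $\|\mathcal L_j\|=\infty$ for some $j\ge1$. Then, given all the other variables, at most one value of $\bar Z_j$ makes $\|\mathcal L\|$ finite. But $\lambda_j\ge1$, so $\bar Z_j$ takes no value with probability greater than $1/\e$, contradicting \eqref{eq:half}. So $\|\mathcal L_j\|<\infty$ for all $j\ge1$. It follows that the event $\|\mathcal L\|<\infty$ is unaffected by changing finitely many $\bar Z_j$, and Kolmogorov's zero--one law proves the claim.

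Consequently $\inf_{\mathcal B}W\ge\e^{-\|\mathcal L\|}>0$ almost surely. Choose $b>0$ with $\Prob(\inf_{\mathcal B}W>4b)\ge1-\eps$, and then $m_0$ with $\sum_{m>m_0}\eta^m\le\eps b$. By \eqref{eq:limlevel}, the terms of $W$ with $e(F)>m_0$ have total norm at most $b$ with probability at least $1-\eps$. The minimum over $\mathcal B$ of the sum of the other terms is a continuous function of finitely many coefficients. Hence, with probability at least $1-2\eps-o(1)$,
\begin{equation}\label{eq:trunc}
\min_{s\in\mathcal B}\sum_{e(F)\le m_0}n^{c(F)}Y_F\,s^F>3b.
\end{equation}

Let $T$ be $K$-sparse with girth greater than $m_0$, and put $s_\tau=\sub(\tau,T)/n$. Then $s\in\mathcal B$, and all subgraphs of $T$ with at most $m_0$ edges are forests. Since the degrees are bounded, every fixed forest $F$ satisfies $\sub(F,T)=n^{c(F)}(s^F+o(1))$ uniformly in $T$. So the terms of \eqref{eq:expansion} with at most $m_0$ edges add up to the sum in \eqref{eq:trunc} plus $o_p(1)$, uniformly in $T$. By \eqref{eq:level}, with probability at least $1-\eps$ the other terms contribute at most $b$ in absolute value, for all $T$ at once. The lemma follows.
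\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take $C\ge C_0$. By Lemmas~\ref{lem:embed} and~\ref{lem:const}, both $\max_TX_T$ and $1/\min_TX_T$ are bounded in probability, where $T$ ranges over the $k$-graphs in the theorem. This remains true after conditioning on simplicity, whose probability is bounded away from zero. It follows, using $\E X_T=1$ for the upper bound, that $\E(X_T\mid\cf_0\text{ is simple})$ lies between two positive constants independent of $T$. On simple configurations, $X_T$ is proportional to the number of copies of $T$.
\end{proof}

\section{Getting rid of loops and double edges}\label{sec:loops}

When $d$ grows, simplicity is too unlikely to condition on. For slowly growing $d$ we repair the configuration instead.

\begin{lemma}\label{lem:switch}
If $2\le d\le\log^3n$ and $D=\lfloor\sqrt n\rfloor$, then there is a coupling in which a.a.s.\ every proper edge of $\cf(n,d,D)$ is an edge of $\Hnd$.
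\end{lemma}

\begin{proof}
A \emph{loop} is a block that meets fewer than $k$ cells, and a \emph{double} is a pair of blocks that give the same proper edge. Both are called \emph{defects}. Let $\ec_{l,h}$ be the set of configurations with $M$ blocks, $l$ loops and $h$ doubles, in which every loop meets $k-1$ cells and no two defects meet a common cell. In $\cf_0$ the expected number of loops is $O(d)$, and that of doubles is $O(d^2n^{2-k})$. The expected number of violations of the last two conditions is at most $n^{-1+o(1)}$. So a.a.s.\ $\cf_0\in\ec_{l,h}$ for some $l,h\le\log^7n$, with $h=0$ unless $k=2$. Given its class, $\cf_0$ is uniform in it.

We remove the defects one at a time, doubles first. Let $\ec=\ec_{l,h}$ be the current class. The next class is $\ec'=\ec_{l,h-1}$ if $h>0$, and $\ec'=\ec_{l-1,0}$ otherwise. A \emph{switching} from $P\in\ec$ is given by
\begin{itemize}
\item an ordered block $(x_1,\dots,x_k)$ in a defect of the kind being removed, and
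\item points $y_1,\dots,y_k$ in $k$ distinct blocks that belong to no defect,
\end{itemize}
such that exchanging $x_i$ with $y_i$ for every $i$ produces some $P'\in\ec'$.

Call two nodes of the incidence graph \emph{far} if their distance exceeds $10$. Each node is far from all but $n^{o(1)}$ others. The number of choices of $(x_i)$ is the same for all $P\in\ec$. Of the $N^k$ sequences $(y_i)$, all but a fraction $n^{-1+o(1)}$ have their blocks far from each other and from all defects, and every such sequence gives a switching.

Next we count the switchings that lead to a given $P'\in\ec'$. The sequence $(y_i)$ is one of the $k!M$ ordered blocks of $P'$. If a loop was removed, $(x_i)$ is a sequence of distinct points meeting exactly $k-1$ cells, and the number of these does not depend on $P'$. If a double was removed, then $k=2$, and $(x_1,x_2)$ is obtained by choosing an ordered block of $P'$ and another point in the cell of each of its points; there are $N(d-1)^2$ such choices. Conversely, a choice as above does reverse a switching provided that the cells of $(x_i)$ are far from all defects and, in the case of a loop, from each other, and that the block $(y_i)$ is far from these cells and from all defects. Again this excludes a fraction at most $n^{-1+o(1)}$ of the choices.

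Now let $P$ be uniform in $\ec$, choose $(x_i)$ uniformly, and let $y_1,\dots,y_k$ be independent uniform points. By the two counts, we obtain a switching with probability at least $1-n^{-1+o(1)}$, and the result is within total variation distance $n^{-1+o(1)}$ of the uniform distribution on $\ec'$. After at most $2\log^7n$ steps we are within distance $o(1)$ of a uniform simple configuration. Its proper edges can therefore be coupled to coincide with $\Hnd$ a.a.s.

All the points $y_i$ can be read from a list of $\lceil2k\log^7n\rceil$ independent uniform points, sampled independently of $\cf_0$. Given its size, the set of blocks of $\cf_0$ hit by the list is uniform. Extend it at random to a set of $D$ blocks, and delete these from $\cf_0$ to form $\cf$. Every block of $\cf$ that belongs to no defect of $\cf_0$ survives all the switchings. A.a.s.\ the list hits no defect of $\cf_0$, and then one block of each double survives too.
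\end{proof}

For larger $d$ we go through $\Gn m$.

\begin{proof}[Proof of Theorem~\ref{thm:Gnm}]
Let $d$ be the least multiple of $k$ with $d\ge K^{C_0}$. Let $H$ be the set of proper edges of $\cf_0$, conditioned to contain every $K$-sparse $k$-graph. By Lemma~\ref{lem:embed}, the condition has probability at least $3/4$. By \eqref{eq:spread}, we get $\Prob(S\subset H)\le q^{|S|}$ for all $S$, where $q=2k!\,\e^kd\,n^{1-k}$. Also $|H|\le M$, and $\log M=O(\log n)$ because $K\le n^k$. By Theorem~\ref{thm:FKNP}, some $m=O(dn\log n)$ is enough, and this is at most $K^{C'}n\log n$ for a suitable $C'\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C=\max\{C_0,6C'\}$. By passing to subsequences, it is enough to treat the following ranges of $d$ separately.

If $d$ is constant, we may increase $K$ to the constant $d^{1/C}$. Since $g\to\infty$, Lemma~\ref{lem:const} shows that a.a.s.\ $X_T>0$ for all the relevant $T$, and we condition on simplicity. If $d\to\infty$ and $d\le\log^3n$, then $\eta\to0$, and we combine Lemmas~\ref{lem:embed} and~\ref{lem:switch}.

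Let $d>\log^3n$ and $m=\lceil K^{C'}n\log n\rceil$. Then $m\le2d^{1/6}n\log n=o(nd)$. If $k=2$ or $d\le n^{3/2}$, we combine Theorems~\ref{thm:Gnm} and~\ref{thm:sandwich}.

Finally, let $k\ge3$ and $d>n^{3/2}$. The union of $\lfloor M/m\rfloor\ge n^{6/5}$ independent copies of $\Gn m$ can be extended at random to $\Gn M$. By Theorem~\ref{thm:Gnm}, $\Gn M$ therefore misses some $K$-sparse $k$-graph with probability at most $2^{-n^{6/5}}$. It remains to show that $\Gn M$ is regular with probability at least $n^{-kn}$. There are at most $n^{kn}$ degree sequences, so we only need the regular one to be a most likely one.

Suppose that a degree sequence has $d_u\ge d_v+2$. Fix the edges that contain both or neither of $u,v$. For each $(k-1)$-set $S$ avoiding $u$ and $v$, fix also how many of $S\cup\{u\}$ and $S\cup\{v\}$ are edges. If this number is one for exactly $z$ sets $S$, then a realization of the degree sequence amounts to assigning $a$ of these sets to $u$, where $2a-z=d_u-d_v\ge2$. As $\binom za\le\binom z{a-1}$, moving a unit of degree from $u$ to $v$ does not decrease the number of realizations. Repeating this step leads to the regular sequence.
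\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Theorem~\ref{thm:main} shows that (ii) implies (i). Assume (i), and let implied constants depend on $d$. Condition (S1) holds for $K\ge d$. By \eqref{eq:spread}, a connected $F\subset T_n$ appears in $\Hnd$ with probability at most $n^{v(F)}\left(O(n^{1-k})\right)^{e(F)}$. This probability is at least $1/2$ for large $n$, which gives (S3). Further,
\[
\E Z_g\le(Nd)^g\,\frac{(M)_g\,k^{2g}}{(N)_{2g}}\le(\e^2kd)^g .
\]
So if $K$ is large, then $\Hnd$ satisfies (S2) with probability at least $1/2$, and hence $T_n$ satisfies it. Finally, by \eqref{eq:poisson}, for each fixed $g$ the girth of $\Hnd$ exceeds $g$ with probability bounded away from zero. So the girth of $T_n$ tends to infinity.
\end{proof}

\section{Remaining proofs}\label{sec:rest}

\begin{proof}[Proof of Proposition~\ref{prop:crude}]
First let $\nu,\delta$ be as in (a), and work with $\cf=\cf(\nu,d,\delta)$. A uniform placement of $F$ restricts to a uniform placement of every subgraph. Hence, for independent uniform placements $\fee,\psi$ of $F$,
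\begin{equation}\label{eq:kappa}
\E Y_F^2=\E_{\fee,\psi}\,\kappa,\qquad
\kappa:=\sum_{A,B\subset F}(-1)^{|A|+|B|}\,\frac{\Prob(\fee(A)\cup\psi(B)\subset\cf)}{p_{|A|}\,p_{|B|}}.
\end{equation}

The \emph{pattern} of $(\fee,\psi)$ is the pair $(\sigma,\iota)$ of partial injections that $\psi^{-1}\circ\fee$ induces on the vertices and on the flags of $F$. Let $s$ and $t$ be the sizes of their domains. A given pattern occurs with probability
\begin{equation}\label{eq:pattern}
\frac{(\nu-v)_{v-s}}{(\nu)_v}\,\omega,
\end{equation}
where the fraction is the probability of $\sigma$, and $\omega$ is the conditional probability of $\iota$. The number $\omega$ does not depend on $\nu$ or $\delta$. Since the degrees of $F$ are at most $d/2$, we have $\omega\le(2/d)^t$.

Let $J$ be the set of edges $f$ with $\fee(f)\in\psi(F)$, and let $I$ be the set of edges $f$ such that $\fee(f)$ is disjoint from all blocks of $\psi(F)$. Both sets are determined by the pattern. Put $j=|J|$ and $i=|I|$. The domain of $\iota$ contains all $k$ flags of each edge in $J$, and at least one flag of each edge outside $I\cup J$. Thus
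\begin{equation}\label{eq:t}
t\ge(k-1)j+m-i.
\end{equation}

A term of $\kappa$ vanishes unless $\fee(A)\cup\psi(B)$ is a configuration. If it is, put $a=|A|$, $b=|B|$, $h=|\fee(A)\cap\psi(B)|\le j$ and $\mu=\nu d/k-\delta$. By \eqref{eq:pa}, the fraction in \eqref{eq:kappa} equals
\[
G_{b,h}(a):=\frac{(\mu-a)_{b-h}\,(\nu d)_{kb}}{k!^h\,(\nu d-ka)_{k(b-h)}\,(\mu)_b}.
\]
So for each pattern, $\kappa$ is a rational function of $\nu$ and $\delta$. Let $\Phi$ be the sum, over all patterns, of $\kappa$ multiplied by \eqref{eq:pattern}. This gives (a).

Now let $(\nu,\delta)$ be as in (a) or (b), and put $L=|\nu|d/k$. Since $km\le Kv\le K|\nu|$, we have $m/L\le K/d\le1/8$. Also $|\delta|\le L/8$. For complex $a$ with $|a|\le L/2$, every linear factor of $G_{b,h}(a)$ therefore has modulus between $L/4$ and $2kL$. As $(\nu)_v\ne0$, no denominator in $\Phi$ vanishes, which proves (b). The numerator of $G_{b,h}$ has $(k-1)h$ more linear factors than the denominator, so
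\[
|G_{b,h}(a)|\le\e^{O(m)}L^{(k-1)j},\qquad|a|\le L/2.
\]

Fix $B$ and $A\setminus I$. The choice of $A\cap I$ affects neither $h$ nor whether $\fee(A)\cup\psi(B)$ is a configuration. So the sum over $A\cap I$ in \eqref{eq:kappa} is either zero or, up to sign, an $i$-th finite difference of $G_{b,h}$. Such a difference is an average of values of the $i$-th derivative on $[0,m]$. By Cauchy's estimate with radius $L/4$,
\[
|\kappa|\le\e^{O(m)}L^{(k-1)j}\,i!\,(4/L)^i\le K^{O(m)}(|\nu|d)^{(k-1)j}d^{-i}.
\]
The fraction in \eqref{eq:pattern} has modulus at most $\e^{O(m)}|\nu|^{-s}$. Indeed, in case (a) it is at most $1/(\nu)_s\le(\e/\nu)^s$, and in case (b) each linear factor has modulus between $|\nu|/2$ and $2|\nu|$. Using \eqref{eq:t}, we obtain
\[
|\Phi(\nu,\delta)|\le K^{O(m)}d^{-m}\sum_{(\sigma,\iota)}|\nu|^{(k-1)j-s}.
\]

It remains to count patterns. There are $\e^{O(m)}$ choices for $J$ and the domain of $\sigma$. The restriction of $\sigma$ to the vertices of $J$ is an embedding of $J$ into $F$. By Proposition~\ref{prop:count}(i), there are at most $K^{O(m)}v^{c(J)}$ of these. The rest of $\sigma$ can be chosen in at most $v^{s-v(J)}$ ways, and then $\iota$ in at most $(K+1)^{km}$ ways. If $v\le|\nu|\le n$, the last sum is thus at most
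\[
K^{O(m)}\max_{J\subset F}|\nu|^{(k-1)e(J)-v(J)+c(J)}\le K^{O(m)}\max_{J\subset F}n^{x(J)}\le K^{O(m)},
\]
by \eqref{eq:excess}. This proves (c).
\end{proof}

For the last proof we need some notation. For a function $f$ on the subsets of a finite set, let
\[
\nabla f(U):=\sum_{S\subset U}(-1)^{|U\setminus S|}f(S),\qquad\text{so that}\qquad f(S)=\sum_{U\subset S}\nabla f(U).
\]
Multiplying out, we get
\begin{equation}\label{eq:product}
\nabla(f_1f_2)(U)=\sum_{U_1\cup U_2=U}\nabla f_1(U_1)\,\nabla f_2(U_2).
\end{equation}
If $f>0$ and $f(\emptyset)=1$, then $f(S)=\prod_{\emptyset\ne U\subset S}\e^{\nabla\log f(U)}$, and in the same way
\begin{equation}\label{eq:exp}
\nabla f(U)=\sum_{\mathcal U}\prod_{U'\in\mathcal U}\left(\e^{\nabla\log f(U')}-1\right),
\end{equation}
where $\mathcal U$ runs over the families of distinct nonempty sets with union $U$.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
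Here implied constants may depend on $d$ and on the fixed $k$-graphs involved. Fix vertex-disjoint $A,\tau_1,\dots,\tau_r$, where $A$ is a $k$-graph and the $\tau_i$ are trees. Put $X(S):=X_{A\cup\tau_S}$ for $S\subset[r]$. We will show that
\begin{equation}\label{eq:goal1}
\E\big(\nabla X([r])\big)^2=O\left(n^{2x(A)-2r}\right),
\end{equation}
and that, if $A=\emptyset$, $D=0$ and $r\ge1$, then for some affine function $\ell$ of finitely many variables
\begin{equation}\label{eq:goal2}
n^r\,\nabla\log X([r])=\ell(Z_1,Z_2,\dots)+o_p(1),
\end{equation}
the logarithms being defined a.a.s.

\medskip\noindent\emph{Step 1: these two statements suffice.}
Let $f$ be a function on the subgraphs of a forest $F'$. For $B\subset F'$ with components $\tau_1,\dots,\tau_r$, put $\hat f(B)=\sum_{S\subset[r]}(-1)^{r-|S|}f(\tau_S)$. Then $f(B')$ is the sum of $\hat f(B)$ over all unions $B$ of components of $B'$. A given $B$ is such a union exactly when $B'$ consists of $B$ and some edges that avoid the vertices of $B$. Hence
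\begin{equation}\label{eq:dom}
\sum_{B'\subset F'}(-1)^{|F'\setminus B'|}f(B')=\sum_B(-1)^{|F'\setminus B|}\hat f(B),
\end{equation}
where the last sum is over those $B\subset F'$ whose vertex set meets every edge of $F'$. Each such $B$ has at least $c(F')$ components.

For (a), let $F'$ be the union of the tree components of $F$. For every $A\subset F\setminus F'$, apply \eqref{eq:dom} to $f(B)=X_{A\cup B}$, and use \eqref{eq:goal1} and $x(A)\le x(F)$.

For (b), let $\Gamma_F=\sum_{B\subset F}(-1)^{|F\setminus B|}\log X_B$. By \eqref{eq:dom} and \eqref{eq:goal2}, $n^{c(F)}\Gamma_F=\ell_F(Z_1,Z_2,\dots)+o_p(1)$ for an affine $\ell_F$. By \eqref{eq:exp}, $Y_F$ is the sum of $\prod_{B\in\mathcal U}(\e^{\Gamma_B}-1)$ over the families $\mathcal U$ of nonempty subforests with union $F$. We have $\sum_{B\in\mathcal U}c(B)\ge c(F)$, with equality exactly when $\mathcal U$ corresponds to a partition of the set of components of $F$. This gives (b).

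\medskip\noindent\emph{Step 2: irregular spots are rare.}
Distances refer to the incidence graph of $\cf_0$. Let $R$ be a large constant. Let $\Lambda$ be $1+Z_1+\dots+Z_R$ plus the number of pairs of deleted blocks at distance at most $R$. For every fixed $p$,
\begin{equation}\label{eq:moments}
\E\Lambda^p=O(1),\qquad\E(X_A\Lambda^p)=O(1).
\end{equation}
To see the first bound, note that every component of a union of $p$ short cycles contains a cycle, so the expected number of such unions is $O(1)$. Also, given $\cf_0$, a union of $p$ close pairs of blocks splits into clusters of at least two blocks. Each cluster has $O(n)$ possible positions and contributes a factor $O(D^2/n^2)=O(1/n)$ to the probability of deletion. The second expectation is that of $\Lambda^p$ conditioned on $\psi(A)\subset\cf$, for a fixed placement $\psi$. Only $O(1)$ of the objects counted by $\Lambda$ meet the cells of $\psi$, and the others are estimated as before.

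A tree component of $A$ can be placed inside $\cf$ in $O(n)$ ways, and any other component in $O(\Lambda)$ ways. The expected number of placements of $A$ inside $\cf$ is $\Theta(n^{c(A)-x(A)})$. Therefore
\begin{equation}\label{eq:XA}
X_A=O\left(n^{x(A)}\Lambda^{O(1)}\right).
\end{equation}

\medskip\noindent\emph{Step 3: a local formula.}
An \emph{immersion} of $\tau_i$ is a homomorphism from its incidence graph to that of $\cf_0$ which maps vertices to cells, edges to blocks and flags to points, and is injective on the flags at each node. The incidence graph of $\cf_0$ is biregular. So the number of immersions that send a given root vertex to a given cell is a constant, independent of $\cf_0$ and $n$.

Fix $\cf_0$, $\cf$ and a placement $\psi$ of $A$ inside $\cf$. Call an immersion \emph{valid} if it is injective on vertices and avoids both the deleted blocks and the cells of $\psi$. Let $\theta_1,\dots,\theta_r$ be independent uniform immersions of $\tau_1,\dots,\tau_r$. Let $q_\psi(S)$ be the probability that the $\theta_i$, $i\in S$, are valid and no two share a cell. Such tuples of immersions are exactly the extensions of $\psi$ to a placement of $A\cup\tau_S$ inside $\cf$. Thus
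\begin{equation}\label{eq:Xq}
X(S)=\sum_\psi q_\psi(S)\Big/\E\sum_\psi q_\psi(S).
\end{equation}
Let $\chi_{ij}$ indicate that $\theta_i$ and $\theta_j$ share a cell. We expand $\prod_{i<j}(1-\chi_{ij})$ as a sum over graphs and group the terms by components. This gives $q_\psi(S)=\sum_\pi\prod_{B\in\pi}u_B$, where $\pi$ runs over the partitions of $S$ and
\[
u_B:=\E_\theta\Big[\mathbf 1\{\theta_i\text{ is valid for all }i\in B\}\sum_{H}\prod_{ij\in H}(-\chi_{ij})\Big],
\]
with $H$ running over the connected graphs on $B$.

Split $n^{|B|}u_B$ according to the cell $v$ that receives the root of the first tree in $B$. The contribution of $v$ is bounded. It is determined by the ball of some constant radius $\rho$ around $v$, in which the deleted blocks and the cells of $\psi$ are marked. We may assume that $R\ge4\rho$. If the ball is a tree without marks, the contribution is a constant $\alpha_B$, and $\alpha_B=1$ when $|B|=1$. For all but $O(\Lambda)$ deleted blocks, the ball of radius $2\rho$ around the block is a tree with no other mark. Each such block changes the total by the same constant $\beta_B$. Only $O(\Lambda)$ further cells contribute anything other than $\alpha_B$. Therefore
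\begin{equation}\label{eq:u}
u_B=n^{-|B|}\left(n\alpha_B+D\beta_B+\xi_B\right),\qquad\xi_B=O(\Lambda).
\end{equation}
A.a.s.\ the $2\rho$-neighborhood of each cycle counted by $Z_1,\dots,Z_R$ contains no other cycle, and so is determined by the length of the cycle. Hence, if $A=\emptyset$ and $D=0$, then a.a.s.\ each $\xi_B$ equals a fixed linear combination of $Z_1,\dots,Z_R$.

\medskip\noindent\emph{Step 4: taking logarithms.}
For variables $z$ and $y=(y_B)$, put
\[
Q(S;z,y):=\sum_\pi\prod_{B\in\pi}z^{|B|-1}(\alpha_B+y_B),
\]
with $\pi$ running over the partitions of $S$. Note that $Q(S;0,0)=1$. We claim that for $U\ne\emptyset$
\begin{equation}\label{eq:cluster}
\nabla\log Q(U;z,y)=z^{|U|-1}g_U(z,y),
\end{equation}
where $g_U$ is analytic near the origin.

Set $t_B=y_B$ if $|B|=1$, and $t_B=z^{|B|-1}(\alpha_B+y_B)$ otherwise. Then $Q(S)$ is the sum of $\prod t_B$ over all families of disjoint nonempty subsets of $S$. Regard the $t_B$ as independent variables. The Taylor series of $\nabla\log Q(U)$ consists of those terms of $\log Q(U)$ whose sets $B$ have union $U$. Moreover, the sets occurring in any term form a connected hypergraph. Indeed, if they split into two groups with disjoint unions, then setting all other variables to zero makes $Q(U)$ a product of two polynomials, one for each group, and its logarithm has no mixed terms. A connected family with union $U$ satisfies $\sum(|B|-1)\ge|U|-1$, which proves \eqref{eq:cluster}.

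By \eqref{eq:u}, $q_\psi(S)=Q(S;1/n,(D\beta+\xi)/n)$. We compare it with the deterministic quantity $q_0(S):=Q(S;1/n,D\beta/n)=1+o(1)$, and put $f_\psi:=q_\psi/q_0$. If $\Lambda\le\sqrt n$, then for $U\ne\emptyset$
\begin{equation}\label{eq:logf}
\nabla\log f_\psi(U)=n^{1-|U|}\left(g_U\Big(\frac1n,\frac{D\beta+\xi}n\Big)-g_U\Big(\frac1n,\frac{D\beta}n\Big)\right)=O\left(\Lambda n^{-|U|}\right).
\end{equation}
Then \eqref{eq:exp} gives
\begin{equation}\label{eq:f}
\nabla f_\psi(U)=O\left(\Lambda^{O(1)}n^{-|U|}\right).
\end{equation}
Since $f_\psi=O(1)$, the bound \eqref{eq:f} also holds when $\Lambda>\sqrt n$ or $U=\emptyset$.

\medskip\noindent\emph{Step 5: normalizing.}
Let $f(S)$ be $\sum_\psi f_\psi(S)$ divided by the expected number of placements of $A$ inside $\cf$, and let $\gamma(S)=\E f(S)$. By \eqref{eq:Xq}, $X=f/\gamma$. By \eqref{eq:f} and \eqref{eq:moments},
\[
\nabla f(U)=O\left(X_A\Lambda^{O(1)}n^{-|U|}\right),\qquad\nabla\gamma(U)=O\left(n^{-|U|}\right).
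\]
As $\gamma(\emptyset)=1$, we have $\gamma=1+O(1/n)$. So $1/\gamma$ and $\log\gamma$ are fixed polynomials in $\gamma$ up to an error $O(n^{-r})$. By \eqref{eq:product}, both $\nabla(1/\gamma)(U)$ and $\nabla\log\gamma(U)$ are $O(n^{-|U|})$. One more application of \eqref{eq:product} gives
\[
\nabla X([r])=O\left(X_A\Lambda^{O(1)}n^{-r}\right),
\]
and \eqref{eq:goal1} follows from \eqref{eq:XA} and \eqref{eq:moments}.

Finally, let $A=\emptyset$ and $D=0$. There is only the empty placement $\psi$, so $\log X=\log f_\psi-\log\gamma$. By \eqref{eq:logf},
\[
n^r\,\nabla\log f_\psi([r])=\sum_B\frac{\partial g_{[r]}}{\partial y_B}(0,0)\,\xi_B+o_p(1),
\]
and by Step 3 the sum is a.a.s.\ a fixed linear combination of $Z_1,\dots,Z_R$. By \eqref{eq:pa}, each $\gamma(S)$ is a rational function of $n$, and it tends to one. So $\nabla\log\gamma([r])$ is an analytic function of $1/n$ near zero. Since it is $O(n^{-r})$, the sequence $n^r\,\nabla\log\gamma([r])$ converges. This proves \eqref{eq:goal2}.
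\end{proof}

\section{Concluding Remarks}

\begin{remark}
Theorem~\ref{thm:main} has no girth condition when $d\to\infty$, however slowly. It follows that for all $K$ and $\eps>0$ there is $d_0$ such that, for every constant $d\ge d_0$ and all large $n$, the $k$-graph $\Hnd$ contains every $K$-sparse $k$-graph with probability at least $1-\eps$.
\end{remark}

\begin{remark}
The proof shows that the number of copies of $T$ is positive without constructing one. It would be interesting to know for which $T$ a copy can be found in polynomial time, especially when $k\ge3$.
\end{remark}

\begin{remark}
We have not optimized the exponent $C$, and the method does not recover the exact thresholds of \cite{CFMR,AGIR,GIL}. For forests of maximum degree $\Delta$ the degree $d$ cannot be linear in $\Delta$: for $k=2$, star factors already need $d$ of order $\Delta\log\Delta$ \cite{DHZ}. It is natural to guess that stars are the worst case.
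\begin{conjecture}
For every $k\ge2$ there is a constant $C$ such that the conclusion of Corollary~\ref{cor:trees} holds for every fixed $\Delta\ge2$ and all $d\ge C\Delta\log\Delta$.
\end{conjecture}
\end{remark}

\end{document}
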